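\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{cnstr}[thm]{Construction}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\cyc}{\langle c\rangle}

\begin{document}

\title{Folding the leaf space of a taut foliation onto the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a taut foliation of a closed orientable hyperbolic 3-manifold $M$ whose leaves have cyclic fundamental groups. We construct a faithful action of $\pi_1(M)$ on $\R$ and an equivariant, strictly monotone map to $\R$ from the leaf space of the universal cover. If $\F$ is co-oriented, the map becomes a local homeomorphism after a Denjoy blow-up. This proves Zung's conjecture on surgeries of mixed sign for all hyperbolic surgeries, with his foliation replaced by a blow-up. We also obtain actions on $\R$ from pseudo-Anosov flows with non-orientable foliations, provided that every singular orbit has an even number of prongs.
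\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A taut foliation $\F$ of a closed 3-manifold $M$ gives an action of $\pi_1(M)$ on a simply connected 1-manifold, the leaf space $L$ of the lift of $\F$ to the universal cover. Write $\lambda<\mu$ if a positively transverse arc runs from $\lambda$ to $\mu$. This is a partial order, and it is total only when $L\cong\R$.

The L-space conjecture \cite{BGW} predicts that $\pi_1(M)$ acts faithfully on $\R$ whenever $\F$ is co-orientable. Thurston asked for more: an action on $\R$ which is compatible with $\F$ (see \cite[Section 8.1]{CalProb} and \cite[Section 1]{Zung}). Call a map $f\colon L\to\R$ \emph{monotone} if $\lambda<\mu$ implies $f(\lambda)\le f(\mu)$, and \emph{strictly monotone} if it implies $f(\lambda)<f(\mu)$. The question is which foliations admit a nonconstant monotone map that is equivariant for some action on $\R$. Apart from the case $L\cong\R$, the closest earlier results are these.

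\begin{itemize}
\item Calegari found such maps for certain foliations with one-sided branching \cite{CalOne}. Zhao proved that $\pi_1(M)$ is left-orderable for all co-orientable foliations with one-sided branching \cite{ZhaoOne}, and constructed foliations with at most one-sided branching on many fillings of mapping tori whose monodromy reverses the co-orientation \cite{ZhaoFill}.
\item If every set of non-separated leaves carries an invariant linear order, then Zhao obtains a left-order from an order on the ends of $L$ \cite{ZhaoCat}. This applies to Anosov foliations, and to surgeries on co-orientable pseudo-Anosov flows at distance one from the degeneracy slope.
\item Zung treated surgeries on closed orbits in the mapping torus of a pseudo-Anosov map which has orientable invariant foliations and preserves their orientations. Every surgery avoiding the degeneracy slopes carries a taut foliation. When the slopes all have the same sign, he constructs a continuous, monotone, equivariant map $L\to\R$ \cite[Theorem 1.2]{Zung}.
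\end{itemize}

Zung conjectured that the sign condition is unnecessary \cite[Conjecture 8.1]{Zung}. In the same section he asked whether the map can be made strictly monotone, and suggested that a parity condition should suffice in place of orientability. For hyperbolic manifolds, our main theorem needs neither a flow nor a fibration. Throughout, the trivial group counts as cyclic.

\begin{thm}\label{thm:main}
Let $\F$ be a taut foliation of a closed orientable hyperbolic 3-manifold $M$, and suppose that every leaf has cyclic fundamental group.
\begin{enumerate}
\item There is a faithful action of $\pi_1(M)$ on $\R$ with no global fixed point, and an equivariant, strictly monotone map $f\colon L\to\R$. An element preserves the orientation of $\R$ if and only if it preserves that of $L$.
\item If $\F$ is co-oriented, then it has a Denjoy blow-up $\F'$, along at most countably many leaves, whose leaf space admits an equivariant, orientation preserving local homeomorphism onto $\R$. The foliation $\F'$ is taut.
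\end{enumerate}
\end{thm}

In the co-oriented case, $\pi_1(M,p)$ therefore has a left-order in which every positively transverse loop based at $p$ is positive. Some blow-up is needed in (2) in general; see Section \ref{sec:remarks}.

\begin{cor}\label{cor:zung}
Let $\varphi$ be a pseudo-Anosov map of a closed orientable surface which has orientable invariant foliations and preserves their orientations. Let $M$ be obtained from its mapping torus by surgery on finitely many closed orbits, along non-degeneracy slopes of arbitrary signs. If $M$ is hyperbolic, then it has a taut foliation whose leaf space admits a continuous, strictly monotone map to $\R$, equivariant for a faithful, orientation preserving action of $\pi_1(M)$.
\end{cor}

This is the conclusion of \cite[Conjecture 8.1]{Zung} for hyperbolic $M$, with strict monotonicity added. By the hyperbolic Dehn surgery theorem, $M$ is hyperbolic once finitely many slopes on each orbit are excluded.

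The corollary falls short of the strongest reading of the conjecture in two respects. We do not treat non-hyperbolic surgeries. Also, our foliation is a Denjoy blow-up of Zung's. On his foliation itself we obtain a strictly monotone map, but it may have countably many jumps. Neither limitation is present in his theorem for slopes of one sign.

Our next result confirms Zung's suggestion about parity for hyperbolic manifolds.

\begin{thm}\label{thm:even}
Suppose that a closed orientable hyperbolic 3-manifold $M$ carries a pseudo-Anosov flow in which every singular orbit has an even number of prongs. Then $\pi_1(M)$ acts faithfully on $\R$ with no global fixed point, possibly reversing orientation. There is an equivariant, strictly monotone map to $\R$ from the leaf space of the lifted stable foliation.
\end{thm}

All three results come from the following statement. A \emph{branched line} is a connected, simply connected, second countable, oriented 1-manifold, not necessarily Hausdorff.

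\begin{thm}\label{thm:line}
Let $G$ be the fundamental group of a closed orientable hyperbolic 3-manifold. Let $G$ act on a branched line $L$ with cyclic point stabilizers, and let $G^+$ be the subgroup preserving orientation. Suppose that
\begin{equation}\label{eq:taut}
\text{for every }\lambda\in L\text{ there is }g\in G^+\text{ with }\lambda<g\lambda .
\end{equation}
Then $G$ acts faithfully on $\R$, with no global fixed point and with orientation preserving subgroup $G^+$. Moreover, there are compact intervals $J(\lambda)\subset\R$, possibly points, which cover $\R$ and satisfy:
\begin{enumerate}
\item[(a)] $J(g\lambda)=gJ(\lambda)$;
\item[(b)] if $\lambda<\mu$, then $\max J(\lambda)<\min J(\mu)$;
\item[(c)] for every open interval $I\subset L$, the union of the $J(\lambda)$ with $\lambda\in I$ is an open interval.
\end{enumerate}
\end{thm}

The basic obstruction to ordering $L$ is an element which cyclically permutes finitely many non-separated leaves. Zung removes it by gluing the branches together along invariant rays \cite[Construction 5.2]{Zung}, in the spirit of a Stallings fold. As he observes, the quotient branches again. Our contribution is a choice of gluing maps for which all stabilizers remain cyclic, so that the process can be repeated indefinitely. The limit need not be a line. However, its point stabilizers are closed under taking roots, and this is enough to order it by methods of Antol\'in--Dicks--\v Suni\'c \cite{ADS}, Dicks--\v Suni\'c \cite{DS} and Zhao \cite{ZhaoCat}.

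We fix notation in Section \ref{sec:notation}, and deduce the results on foliations and flows from Theorem \ref{thm:line} in Section \ref{sec:foliations}. Section \ref{sec:fold} constructs a single fold, and Section \ref{sec:roots} iterates it. Section \ref{sec:order} orders the limit and proves Theorem \ref{thm:line}.

\section{Notation and conventions}\label{sec:notation}

From now on, $G$ is the fundamental group of a closed orientable hyperbolic 3-manifold. It is torsion-free. Each nontrivial element lies in a unique maximal cyclic subgroup $C$, and $hCh^{-1}\cap C=1$ for $h\notin C$. We will use the following consequence:
\begin{equation}\label{eq:malnormal}
\begin{gathered}
\text{if nontrivial powers of $c$ and of $hch^{-1}$ lie in a common}\\
\text{cyclic subgroup, then $h$ commutes with $c$.}
\end{gathered}
\end{equation}
Foliations have smooth leaves and continuous tangent planes.

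We recall the standard structure of a branched line $T$; see \cite{HR}, \cite[Chapter 4]{CalBook} and \cite[Sections 2 and 3.1]{ZhaoCat}. Write $x<y$ if a positively oriented path runs from $x$ to $y$. This is a partial order, and the path is a unique embedded interval $[x,y]$.

The \emph{lower germ} of $x$ is the germ at $x$ of the intervals $(w,x)$, and the \emph{upper germ} is defined similarly. Two distinct points are non-separated exactly when they share a lower or an upper germ, and then they are incomparable. The set of all points with a given germ is a \emph{cataclysm} if it has at least two elements, and its elements are \emph{branch points}. The complement of $x$ has two components. The \emph{branch} $B(x)$ consists of $x$ and the component which contains the points above $x$.

A \emph{broken path} is a finite sequence of compact intervals, possibly points, traversed alternately upward and downward. After a downward interval, the path jumps to a different point with the same lower germ. After an upward interval, it jumps to a different point with the same upper germ. The pairs of points at which it jumps are its \emph{cusps}. Any two distinct points are joined by exactly one broken path.

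\begin{conv}\label{conv:tree}
We picture $T$ as an oriented tree by stretching each point to a segment running from its lower germ to its upper germ. A lower germ then has one downward direction, and one upward direction for each point having that germ. Upper germs are similar. Broken paths become geodesics, and $B(x)$ becomes a component of the complement of the lower germ of $x$. The geodesics between finitely many points span a finite tree with oriented edges.
\end{conv}

An \emph{immersion} is an orientation preserving local homeomorphism between branched lines. Immersions are strictly monotone.

\begin{lem}\label{lem:contain}
Let $U\subset T$ be an open interval without branch points, and let $K$ be a compact interval whose endpoints are not in $U$. If $U$ meets $K$, then $U\subset K$.
\end{lem}
\begin{proof}
The set $U\cap K$ is open in $U$ because it avoids the endpoints of $K$. It is closed in $U$ because $K$ is compact and each point of $U$ is separated from every other point of $T$.
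\end{proof}

\begin{defn}
Let $G$ act on $T$. An open interval $U$ is \emph{free} if it has no branch points and $gU\cap U=\emptyset$ for all $g\ne1$. The action is \emph{admissible} if point stabilizers are cyclic and every open interval contains a free interval.
\end{defn}

\begin{lem}\label{lem:blowup}
If $G$ acts on a branched line $L$ with cyclic stabilizers, then there is an admissible action on a branched line $T_0$ and an equivariant continuous surjection $\kappa\colon T_0\to L$ such that $\kappa(z)<\kappa(z')$ implies $z<z'$.
\end{lem}
\begin{proof}
Replace each point of a countable, dense, invariant subset of $L$ by a copy of $[-\infty,\infty]$. For one point in each orbit with nontrivial stabilizer, let a generator of the stabilizer act on the new interval by $s\mapsto\pm2s$, according to its effect on the orientation. Extend equivariantly. Every $s\notin\{0,\pm\infty\}$ in an inserted interval has a free neighbourhood, and such points are dense. Let $\kappa$ collapse the inserted intervals.
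\end{proof}

\section{Leaf spaces of foliations and flows}\label{sec:foliations}

In this section we assume Theorem \ref{thm:line}. It provides an equivariant, strictly monotone map $f\colon L\to\R$ as follows. For one point $\lambda$ in each orbit, the cyclic group stabilizing $\lambda$ has a fixed point in the compact interval $J(\lambda)$. Call it $f(\lambda)$, and extend equivariantly.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The leaf space of a taut foliation is a branched line, and its point stabilizers are the fundamental groups of the leaves \cite[Chapter 4]{CalBook}. Closed transversals in the co-orientation cover give \eqref{eq:taut}. This proves (1).

By (b) and second countability, only countably many $J(\lambda)$ are nondegenerate. Put
\[
L'=\{(\lambda,t): \lambda\in L,\ t\in J(\lambda)\}.
\]
This is the blow-up of $L$ at those points. By (b) and (c), the coordinate $t$ is a chart over each open interval of $L$. Thus $t\colon L'\to\R$ is an equivariant, surjective immersion.

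A co-oriented foliation can be blown up along any countable family of leaves, with prescribed foliated interval bundles inserted \cite[Section 7]{KR}. Whenever $J(\lambda)$ is nondegenerate, insert the bundle whose holonomy is the action of the stabilizer of $\lambda$ on $J(\lambda)$. The resulting foliation $\F'$ has leaf space $L'$. Its leaves are planes and annuli. Since none is compact, $\F'$ is taut.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zung}]
Split open the stable foliation along the surgered and singular orbits, and fill the complementary regions in $M$ with stacks of monkey saddles. For slopes of any signs, this gives a co-oriented taut foliation by planes and annuli \cite[Construction 3.2]{Zung}. Apply Theorem \ref{thm:main}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:even}]
Split open the stable foliation along its singular leaves to obtain a lamination $\Lambda$ by planes, annuli and M\"obius bands. The parity assumption allows us to co-orient the lift $\widetilde\Lambda$ compatibly with the stable foliation. Let $G^+$ be the subgroup preserving this co-orientation. In the corresponding cover of $M$, fill the complementary regions with monkey saddles. This gives a taut foliation.

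Its leaf space $L$ consists of the leaves of $\widetilde\Lambda$, together with an open interval $I_R\cong\R$ for each complementary region $R$ of $\widetilde\Lambda$. These intervals have no branch points, and the walls of $R$ lie at the two ends of $I_R$. The whole group $G$ permutes the leaves of $\widetilde\Lambda$ and the regions $R$. Define a new action on the intervals by letting a generator of the cyclic stabilizer of $R$ act on $I_R$ by $s\mapsto\pm2s$, according to its effect on the co-orientation, and extending equivariantly. Then $G$ acts on $L$ with cyclic stabilizers.

Condition \eqref{eq:taut} holds for leaves of $\widetilde\Lambda$ by tautness. Given $x\in I_R$, choose a wall $\lambda$ at the top of $I_R$ and $g\in G^+$ with $\lambda<g\lambda$. By Lemma \ref{lem:contain}, $[\lambda,g\lambda]$ contains $gI_R$, so $x<\lambda<gx$. Hence Theorem \ref{thm:line} applies.

Finally, send each regular stable leaf to itself, and each singular leaf to the point $0$ of the corresponding $I_R$. This map to $L$ is equivariant and strictly monotone. Compose it with $f$.
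\end{proof}

\section{Folding a cataclysm}\label{sec:fold}

\subsection{Zippers}

An \emph{upward zipper} in $T$ consists of a set $S$ of points with a common lower germ, a half-open interval $[0,\infty)$, and increasing embeddings $\psi_y\colon[0,\infty)\to T$ with $\psi_y(0)=y$ for $y\in S$. We call $S$ its \emph{base}. To \emph{close} the zipper is to identify $\psi_y(s)$ with $\psi_{y'}(s)$ for all $y,y'\in S$ and all $s$. Downward zippers are defined by reversing the orientation.

\begin{lem}\label{lem:zip}
Close a family of upward zippers whose bases are pairwise disjoint. The quotient $T'$ is a branched line, and the quotient map $q\colon T\to T'$ is an immersion.
\end{lem}
\begin{proof}
We first show that comparable points are never identified. Let $t_0,\dots,t_n$ be a chain in which
\[
t_{j-1}=\psi_{y_j}(s_j),\qquad t_j=\psi_{y'_j}(s_j),
\]
where $y_j\ne y_j'$ belong to one base. Suppose that $t_0$ and $t_n$ are comparable or equal. Reversing the chain, assume $t_n\le t_0$. We prove $t_n=t_0$ by induction on $n$.

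For $n\geq1$, form a loop which descends from $t_{j-1}$ to $y_j$, jumps to $y_j'$, and ascends to $t_j$, for each $j$ in turn. Continue the last ascent up to $t_0$. Choose a minimal element among all the $y_j$ and $y_j'$, and let $S$ be the base containing it.

All points of $S$ have the same points below them, so no $y_j$ or $y_j'$ lies strictly below a point of $S$. Consequently no ascent or descent enters or leaves any of the disjoint branches $B(z)$, $z\in S$. Neither does a jump in another base, since that base is disjoint from $S$. The loop thus changes branch exactly at its jumps in $S$, and there are at least two such jumps.

Let $j<k$ be consecutive ones. Then $y_k=y_j'$, so $t_j$ and $t_{k-1}$ lie on the same interval of the zipper. By induction they are equal, whence $s_j=s_k$. We can now pass from $t_{j-1}$ to $t_k$ in at most one step. This shortens the chain and completes the induction.

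Extend each gluing map $\psi_{y'}\psi_y^{-1}$ by the identity on a common interval below $y$ and $y'$. The equivalence relation is then generated by homeomorphisms between open intervals, so $q$ is open. It is injective on intervals. Hence $T'$ is a connected, second countable, oriented 1-manifold, and $q$ is a local homeomorphism.

Given a covering space of $T'$, lift $q$ to it. Each extended gluing map has connected domain and fixes a point, so the lift is invariant under it. The lift therefore descends to a section over $T'$. Thus $T'$ is simply connected.
\end{proof}

\subsection{The gluing maps}

For the rest of this section, fix the following data:
\begin{itemize}
\item an admissible action of $G$ on $T$;
\item a generator $c$ of a maximal cyclic subgroup of $G^+$;
\item a point $y$ whose orbit $S=\cyc y$ consists of $p$ points with a common lower germ, where $2\le p<\infty$;
\item a half-open interval $A$, with least point $y$, which is invariant under $c^p$.
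\end{itemize}
Let $B$ be the union of the branches $B(z)$, $z\in S$, and let $F$ be the fixed set of $c^p$ in $A$. We call the finite sets $h\cyc t$, for $h\in G$ and $t\in F$, \emph{packets}.

\begin{lem}\label{lem:packets}
If $h\notin\cyc$ commutes with $c$, then $hB\cap B=\emptyset$. If $h\cyc t$ meets $\cyc t'$, where $t,t'\in F$, then $h\in\cyc$ and $t=t'$.
\end{lem}
\begin{proof}
Let $v$ be the lower germ of $S$. An element $h$ as in the first statement lies in the maximal cyclic subgroup of $G$ containing $c$, and so reverses orientation. Thus $hv$ is an upper germ, and $hv\neq v$. Both germs are fixed by $c$. Since $c$ moves each branch of $B$ off itself, no such branch contains $hv$. Likewise no branch of $hB$ contains $v$. In the tree of Convention \ref{conv:tree}, it follows that $B$ and $hB$ are disjoint.

For the second statement, a common point is fixed by both $c^p$ and $hc^ph^{-1}$. By \eqref{eq:malnormal}, $h$ commutes with $c$, so $h\in\cyc$ by the first statement. Then $t=t'$, because $\cyc t$ meets $B(y)$ only in $t$.
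\end{proof}

Gluing the intervals $c^iA$ equivariantly amounts to choosing a $p$th root of $c^p|_A$. We choose one which, away from $F$, places all but one of any $p$ glued points in a system of disjoint free intervals.

\begin{cnstr}\label{cnstr:fold}
Take a maximal family of free intervals $U_i$ whose translates $gU_i$ are all pairwise disjoint. By admissibility, the union of these translates is dense. In each $U_i$, choose disjoint nondegenerate compact intervals $W_{i,1},W_{i,2},\dots$ accumulating only at an end of $U_i$.

Let $O_1,O_2,\dots$ be the components of $A\setminus F$. Since $O_k$ is connected and $c^p$-invariant, it has a point $s$ outside all the $gU_i$. The compact interval between $s$ and $c^ps$ meets some $gU_i$, and contains it by Lemma \ref{lem:contain}. For one such choice of $g$ and $i$, put $W_k=gW_{i,k}$. The intervals $hW_k$, for $h\in G$ and $k\geq1$, are the \emph{sinks}. They are pairwise disjoint. Each has a free neighbourhood which meets no other sink.

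We now parameterize $O_k$ by $\R$ so that
\[
c^p(s)=s+p,\qquad W_k=[1,p].
\]
The parameter may run against the orientation of $T$. First choose it on every $W_k$. This gives all sinks a $G$-invariant length.

It remains to parameterize the interval $[0,1]$ between $c^{-p}W_k$ and $W_k$. We call this interval and its translates \emph{steps}. By Lemma \ref{lem:contain}, any sink meeting the interior of a step is contained in that interior. Choose the parameter so that some subinterval disjoint from all sinks has length $1/2$. Then adjust it on each sink inside the step so that it is affine there. Extend the parameter to $O_k$ using $c^p$.

Let $r\colon A\to A$ be the identity on $F$, and the map $s\mapsto s+1$ on each $O_k$. Then $r$ is a homeomorphism with $r^p=c^p|_A$. The maps
\[
\psi_i=c^ir^{-i}\colon A\to c^iA,\qquad i\in\Z/p,
\]
form an upward zipper with base $S$. Since $c\psi_i=\psi_{i+1}r$, its identifications are $c$-invariant. Translating by $G$ gives one zipper for each coset $h\cyc$. It is upward if $h\in G^+$ and downward otherwise. Let $q\colon T\to T'$ be the quotient map obtained by closing all of them. We call $q$ a \emph{fold along $A$}.
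\end{cnstr}

\subsection{Properties of a fold}

\begin{prop}\label{prop:fold}
The space $T'$ is a branched line, $q$ is an equivariant immersion, and the action on $T'$ is admissible. Moreover:
\begin{enumerate}
\item[(i)] $q(cy)=q(y)$ and $q(cA)=q(A)$;
\item[(ii)] if $z\in B\setminus\cyc A$ is fixed by a nontrivial power of $c$, then $z$ is identified with no other point having nontrivial stabilizer.
\end{enumerate}
\end{prop}
\begin{proof}
Property (i) is immediate. We prove the rest in four steps.

\emph{Step 1: the equivalence classes.} Cut $W_k$ into the \emph{pieces} $[j,j+1)$, $1\le j\le p-1$, omitting its endpoint $p$. Define
\[
\pi(s)=c^j(s-j)\qquad\text{for }s\in[j,j+1).
\]
Extend $\pi$ equivariantly to the translates of the pieces. This is possible because the sinks are disjoint. Thus $\pi$ maps each piece homeomorphically onto a half-open step. Over any sink in that step, $\pi$ is affine and expands length by a factor of at least $2$.

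For $s\in[n,n+1)\subset O_k$, the zipper identifies the $p$ points $c^i(s-i)$. One of them is $c^n(s-n)$. The others lie in the domain of $\pi$, and $\pi$ sends them to $c^n(s-n)$. Over $F$, the zipper identifies the points of each packet. So the equivalence relation is generated by the relations $z\sim\pi(z)$ and the collapse of each packet.

Call a point \emph{terminal} if it lies outside the domain of $\pi$. Points with nontrivial stabilizer, and in particular the points of packets, are terminal. Two points are related through $\pi$ exactly when their forward orbits meet. By Lemma \ref{lem:packets}, distinct packets are disjoint. Hence every equivalence class has one of three types:
\begin{enumerate}
\item it has exactly one terminal point;
\item its terminal points form a packet;
\item it has no terminal point, and any two of its points have infinite forward orbits which meet.
\end{enumerate}

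This proves (ii). Indeed, if $z$ were identified with another terminal point, it would lie in a packet $h\cyc t\subset hB$. Then $h$ commutes with $c$ by \eqref{eq:malnormal}, and $h\in\cyc$ by Lemma \ref{lem:packets}. This contradicts $z\notin\cyc A$.

\emph{Step 2: the quotient.} By Lemma \ref{lem:packets}, the bases of all the zippers are pairwise disjoint. First close the upward zippers, using Lemma \ref{lem:zip}. The description in Step 1 applies to this partial quotient, with $G^+$ in place of $G$. The points in the downward bases are terminal and lie in no packet of an upward zipper, so they remain distinct. Now apply Lemma \ref{lem:zip} to the images of the downward zippers. Thus $T'$ is a branched line and $q$ is an immersion.

\emph{Step 3: stabilizers.} A class of type (1) has the same stabilizer as its terminal point. The stabilizer of a class of type (2) preserves a packet, so it lies in a conjugate of $\cyc$ by Lemma \ref{lem:packets}.

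Consider a class of type (3), and a forward orbit $z_n=\pi^n(z_0)$ in it. The initial point of a piece is sent to the omitted endpoint of a sink, which is terminal. So every $z_n$ is interior to a piece, and $\pi$ is an affine expansion near $z_n$. If $z_m=z_n$ with $m<n$, then $\pi^{n-m}$ would identify a point near $z_m$ with a different, comparable point. This is impossible by Step 2. Hence the $z_n$ are distinct.

If $g$ stabilizes the class, then $gz_m=z_n$ for some $m$ and $n$. Since the $z_n$ are distinct, $n-m$ depends only on $g$. It defines a homomorphism from the stabilizer to $\Z$. An element of the kernel fixes a point of a sink, and so is trivial. Thus the stabilizer is cyclic.

\emph{Step 4: free intervals.} Let $I\subset T$ be an open interval. We must find a free interval in $q(I)$.

First we arrange that $I$ is not contained in a sink. Suppose that it is. If $I$ contains the initial point of a piece, then $\pi$ sends a short subinterval to an interval disjoint from all sinks, at the start of a step. Otherwise $I$ lies in one piece, and we replace it by $\pi(I)$. The new interval either is not contained in a sink or is at least twice as long. Lengths in sinks are at most $p-1$, so this process stops.

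Now $I$ meets some $gU_i$ in a point outside all sinks. Otherwise its intersection with some sink would be nonempty, open and closed in $I$. Hence $I$ contains a free interval $U$ disjoint from all sinks. Each point of $U$ is the only terminal point in its class, so the translates of $q(U)$ are pairwise disjoint.

It remains to see that $q(U)$ has no branch points. By Lemma \ref{lem:contain}, any step which meets $U$ contains $U$ in its interior. So $\pi^{-1}(U)$ is a disjoint union of open intervals in the interiors of pieces, each mapped homeomorphically onto $U$. These intervals are free and contain no endpoint of a step, so the argument repeats. It follows that
\[
q^{-1}(q(U))=\bigsqcup_{n\ge0}\pi^{-n}(U)
\]
is a disjoint union of free intervals, each mapped homeomorphically onto $q(U)$.

Suppose that $q(w)$ shares a germ with a point $u\in q(U)$. A short interval representing the corresponding germ of $w$ lies in one of these free intervals. There it converges to the preimage of $u$. That preimage is not a branch point, so it equals $w$. Hence $q(w)=u$.
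\end{proof}

Reversing the orientation of $T$ gives the same construction for an orbit with a common upper germ. We call this a fold as well.

\section{Closing stabilizers under roots}\label{sec:roots}

\begin{lem}\label{lem:root}
Let the action on $T$ be admissible, and let $c$ generate a maximal cyclic subgroup of $G^+$. Suppose that $c^mx=x$ for some $m\ge1$. After finitely many folds, $c$ fixes the image of $x$.
\end{lem}
\begin{proof}
Suppose that $cx\ne x$. The element $c$ acts on the finite tree spanned by $\cyc x$. It preserves the orientations of edges, so it fixes a vertex. Let $v$ be the fixed vertex nearest to $x$. The edge from $v$ toward $x$ and its image under $c$ are distinct, and they are both outgoing or both incoming. So $v$ is a germ, and the broken path from $x$ to $cx$ has a \emph{middle cusp} $(y,cy)$ at $v$. Its part from $cy$ to $cx$ is the image under $c$ of its part from $y$ to $x$. By uniqueness of broken paths, $c^m$ fixes the endpoints of all its intervals.

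By symmetry, assume that $v$ is a lower germ. Let $p=|\cyc y|$, so $2\le p\le m$. Let $[y,b]$ be the first interval of the broken path from $y$ to $x$, taking $b=y$ if $y=x$.

\emph{Case 1: $b\ne y$.} If $c^pb=b$, put $y'=b$ and $A=[y,b)$.

Otherwise, let $A$ be the intersection of the finitely many intervals $c^{pn}[y,b]$, $n\in\Z$. Their upper endpoints lie in a finite orbit, so distinct ones are incomparable. Thus $A$ contains none of these endpoints, and $A=[y,y')$ for some $y'\in(y,b]$. The point $y'$ is fixed by $c^m$. It is not fixed by $c^p$, since it does not lie in $A$. As $y'\in B(y)$, its orbit under $c$ has more than $p$ elements.

In both situations, fold along $A$. The part of the broken path from $y'$ to $x$ lies in $B(y)\setminus A$. By Proposition \ref{prop:fold}(ii), its cusps and those of its translate remain cusps. Moreover, $q(y')$ and $q(cy')$ are distinct and share a lower germ. They form the middle cusp of the new broken path. The number of cusps is unchanged. Either the new first interval is a point, or $p$ has increased. Since $p\le m$, finitely many repetitions bring us to Case 2.

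\emph{Case 2: $b=y$.} Choose $w>y$ close enough to $y$ that $w$ and $c^pw$ are comparable or equal. Choose $g\in\{c^p,c^{-p}\}$ with $w\le gw$, and fold along
\[
A=\bigcup_{n\ge0}[y,g^nw).
\]
If $x=y$, we are done. Otherwise the path from $y$ to $x$ begins with a cusp $(y,a)$ at the upper germ of $y$. From $a$ onward, it lies in $B(y)\setminus A$. By Proposition \ref{prop:fold}, the points $q(a)$ and $q(ca)$ are distinct and share an upper germ, and the remaining cusps survive. The three cusps $(a,y)$, $(y,cy)$, $(cy,ca)$ have been replaced by one. Induction on the number of cusps finishes the proof.
\end{proof}

\begin{prop}\label{prop:limit}
Let the action on $T_0$ be admissible. There is an equivariant, surjective immersion $q\colon T_0\to T_\infty$ onto a branched line with cyclic stabilizers, such that the stabilizer in $G^+$ of every point of $T_\infty$ is trivial or maximal cyclic in $G^+$.
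\end{prop}
\begin{proof}
We construct a sequence $T_0\to T_1\to\cdots$, each map being a fold or the identity. When $T_n$ is created, cover it by countably many open intervals. For each such interval $I$, and each generator $c$ of a maximal cyclic subgroup of $G^+$, consider the set of points of $I$ with finite $\cyc$-orbit. Choose a countable subset which is cofinal and coinitial in it. For each chosen point $x$, add the task of making $c$ fix the image of $x$.

By Lemma \ref{lem:root}, any task can be completed by finitely many folds at any later time. It then remains completed. There are countably many tasks at each stage, so we can arrange that all of them are eventually completed.

Let $T_\infty$ be the direct limit. The quotient map from $T_0$ is open and injective on intervals, because this holds at every finite stage. Thus $T_\infty$ is a 1-manifold. Any lift of $q$ to a covering space of $T_\infty$ factors through every $T_n$, since these are simply connected. It therefore descends to a section, and $T_\infty$ is a branched line. Each point stabilizer is an increasing union of cyclic subgroups of $G$, and so is cyclic.

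Suppose that $c^m$ fixes $z\in T_\infty$, where $m\geq1$. Then $c^m$ fixes a preimage of $z$ in some $T_n$. By our choice of tasks, there are fixed points $z_1,z_2$ of $c$ in $T_\infty$ with $z_1\le z\le z_2$. An increasing homeomorphism of $[z_1,z_2]$ fixes all its periodic points. Hence $cz=z$.
\end{proof}

\section{The action on the line}\label{sec:order}

\subsection{Ordering a cataclysm}

The next lemma is an instance of the relative Burns--Hale criterion of Antol\'in, Dicks and \v Suni\'c \cite{ADS}. We include the short proof.

\begin{lem}\label{lem:convex}
Let $H\le G^+$ have infinite index, and let $C\le H$ be trivial or maximal cyclic in $G^+$. Then $H/C$ has an $H$-invariant total order.
\end{lem}
\begin{proof}
Let $K\le H$ be finitely generated and contain $C$ properly. We claim that some nonzero homomorphism $\chi\colon K\to\Z$ vanishes on $C$. By Scott's compact core theorem \cite{Scott}, $K=\pi_1(N)$ for a compact, orientable, irreducible 3-manifold $N$. Its boundary is nonempty, since $K$ has infinite index, and has no sphere components. The Betti number $b_1(N)$ is at least the total genus of $\partial N$. If $b_1(N)\ge2$, the claim is clear. Otherwise $\partial N$ is a torus. It compresses because $G$ contains no $\Z^2$, so $N$ is a solid torus. Then $K\cong\Z$, which forces $C=1$. This proves the claim.

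For $X\subset H\setminus C$, call $\varepsilon\colon X\to\{\pm1\}$ \emph{consistent} if no product
\[
c_0\,x_1^{\varepsilon(x_1)}c_1\cdots x_n^{\varepsilon(x_n)}c_n,\qquad n\ge1,\ x_i\in X,\ c_i\in C,
\]
is trivial. Every finite $X$ has consistent signs, by induction on $|X|$. Indeed, apply the claim to $K=\langle C,X\rangle$. Where $\chi(x)\ne0$, choose $\varepsilon(x)$ so that $\chi(x^{\varepsilon(x)})>0$. On the proper subset $X\cap\ker\chi$, use the inductive hypothesis.

By compactness, $H\setminus C$ has consistent signs. The set $P$ of the corresponding products is a semigroup with $CPC=P$ and $H=P\sqcup C\sqcup P^{-1}$. Declare $gC<hC$ when $g^{-1}h\in P$.
\end{proof}

\subsection{Ordering the branched line}

The following argument adapts the rise index of Dicks and \v Suni\'c \cite{DS}. Zhao counts signed cusps in a similar way in \cite{ZhaoCat}.

\begin{prop}\label{prop:order}
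Let $T_\infty$ be as in Proposition \ref{prop:limit}, and suppose that its action satisfies \eqref{eq:taut}. Then the partial order of $T_\infty$ extends to a total order $\prec$ which is preserved by $G^+$ and reversed by $G\setminus G^+$.
\end{prop}
\begin{proof}
Let $H$ be the stabilizer of a cataclysm. It fixes the common germ, so $H\le G^+$. It has infinite index. Otherwise, take $x$ in the cataclysm and $g\in G^+$ with $x<gx$. Some positive power $g^n$ would lie in $H$, giving comparable points $x<g^nx$ in the cataclysm.

By Lemma \ref{lem:convex}, each $H$-orbit in the cataclysm has an invariant total order. Arrange the orbits in any order. Do this for one cataclysm in each $G$-orbit. Transport the result to the others, reversing it when the transporting element is not in $G^+$. Give a cusp $(a,b)$ the sign $+1$ if $a$ precedes $b$ in its cataclysm, and $-1$ otherwise.

For $x\ne y$, put $d(x,y)=1$ if $y\in B(x)$, and $d(x,y)=-1$ otherwise. Define
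\[
\tau(x,y)=\frac{d(x,y)-d(y,x)}2+\sum\operatorname{sign}(a,b),
\]
where the sum is over the cusps of the broken path from $x$ to $y$. Then $\tau(y,x)=-\tau(x,y)$. The path changes direction at each cusp, so the first term vanishes exactly when the number of cusps is odd. Thus $\tau(x,y)$ is always odd.

We claim that for distinct $x,y,z$,
\begin{equation}\label{eq:defect}
\tau(x,y)+\tau(y,z)+\tau(z,x)=\pm1 .
\end{equation}
Suppose first that one point, say $y$, lies on the broken path between the other two. The cusp terms cancel, and the sum is $(d(y,z)-d(y,x))/2=\pm1$.

Otherwise the three points span a tripod whose centre is a germ. The terms involving $d$ cancel, and so do the cusps on the legs. If all three legs leave the centre upward, or all downward, what remains is the sum of three signs comparing three elements of an ordered set cyclically. This is $\pm1$. If not, exactly one of the three paths has a cusp at the centre, and again the sum is $\pm1$.

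Declare $x\prec y$ when $\tau(x,y)>0$. If $x\prec y\prec z$, then \eqref{eq:defect} gives $\tau(x,z)\ge1$. So $\prec$ is a total order. If $x<y$, then $\tau(x,y)=1$. Finally, $\tau$ is preserved by $G^+$ and changes sign under the other elements of $G$.
\end{proof}

\subsection{The intervals $J(\lambda)$}

\begin{proof}[Proof of Theorem \ref{thm:line}]
Take $\kappa\colon T_0\to L$ from Lemma \ref{lem:blowup}, and $q\colon T_0\to T_\infty$ from Proposition \ref{prop:limit}. Then
\begin{equation}\label{eq:mono}
\kappa(z)<\kappa(z')\quad\Longrightarrow\quad q(z)<q(z').
\end{equation}
In particular, $T_\infty$ inherits \eqref{eq:taut}. Let $\prec$ be the order of Proposition \ref{prop:order}.

Choose a countable, dense, invariant set $X\subset T_\infty$. Order $X\times\Q$ lexicographically, using $\prec$ on $X$. This is a countable dense order without endpoints, so its Dedekind completion is $\R$. Let $G$ act by $g(x,t)=(gx,\pm t)$, with the plus sign on $G^+$. This action extends to $\R$, and its orientation preserving subgroup is $G^+$. Its kernel fixes a point of $X$, so it is a normal cyclic subgroup of $G$, and hence is trivial.

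Let $Z=q^{-1}(X)$, which is dense in $T_0$. For $\lambda\in L$, put
\begin{align*}
a(\lambda)&=\sup\{(q(z),t): z\in Z,\ \kappa(z)<\lambda,\ t\in\Q\},\\
b(\lambda)&=\inf\{(q(z),t): z\in Z,\ \kappa(z)>\lambda,\ t\in\Q\}.
\end{align*}
Both sets are nonempty, and the first lies below the second by \eqref{eq:mono}. Define $J(\lambda)=[a(\lambda),b(\lambda)]$. Property (a) is clear.

If $\lambda<\mu$, choose $z\in Z$ with $\lambda<\kappa(z)<\mu$. Then
\[
b(\lambda)\le(q(z),0)<(q(z),1)\le a(\mu),
\]
which proves (b).

Every point below $\lambda$ lies below all points sufficiently near $\lambda$. Hence $a(\mu)\to a(\lambda)$ as $\mu$ approaches $\lambda$ from below. Similarly, $b(\mu)\to b(\lambda)$ as $\mu$ approaches $\lambda$ from above. Together with (b), this shows that along an open interval of $L$ the sets $J(\lambda)$ leave no gaps. This proves (c).

Since $L$ is connected, (c) shows that the union of all the $J(\lambda)$ is an interval. By \eqref{eq:mono}, it contains each point $(q(z),t)$ with $z\in Z$, which lies in $J(\kappa(z))$. So the union is $\R$. Finally, a point of $J(\lambda)$ is moved by any $g$ with $\lambda<g\lambda$. Thus there is no global fixed point.
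\end{proof}

\section{Remarks and questions}\label{sec:remarks}

\begin{itemize}
\item The blow-up in Theorem \ref{thm:main}(2) cannot always be omitted. Take a pseudo-Anosov map with orientable foliations which fixes a singularity together with all its prongs. Fill the stable lamination of its mapping torus with monkey saddles. At the top of the corresponding saddle interval there are two non-separated leaves $\lambda_1,\lambda_2$ in different orbits, fixed by the same nontrivial element $g$. Thicken the orbit of $\lambda_1$ to a product. In the new leaf space, $g$ is the identity just above one of two non-separated points, and has no fixed points just above the other. An equivariant local homeomorphism to $\R$ would conjugate these two germs.

\item For slopes of mixed sign, does Zung's foliation admit a continuous map without further blow-up? Jumps of $f$ inside the saddle regions would be harmless. However, infinitely many folds may make two leaves of the stable lamination non-separated in $T_\infty$, and we do not know how to prevent this.

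\item Does Theorem \ref{thm:main} hold for toroidal manifolds? We used hyperbolicity in \eqref{eq:malnormal} and in Lemma \ref{lem:convex}. The first fails in the presence of Seifert pieces. The proof of the second breaks down for non-cyclic subgroups with first Betti number one, such as knot groups.

\item Can the hypothesis on the leaves be removed? A cyclic leaf group only has to be enlarged by roots, and a homeomorphism of an interval always has roots. For larger leaf groups, one would need to extend an arbitrary action of the leaf group on an interval to an action of the stabilizer of a cataclysm.
\end{itemize}

\begin{thebibliography}{BGW13}

\bibitem[ADS15]{ADS} Y. Antol\'in, W. Dicks and Z. \v Suni\'c, \emph{Left relatively convex subgroups}, arXiv:1503.01736.

\bibitem[BGW13]{BGW} S. Boyer, C. McA. Gordon and L. Watson, \emph{On L-spaces and left-orderable fundamental groups}, Math. Ann. 356 (2013), 1213--1245.

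\bibitem[Cal02]{CalProb} D. Calegari, \emph{Problems in foliations and laminations of 3-manifolds}, arXiv:math/0209081.

\bibitem[Cal03]{CalOne} D. Calegari, \emph{Foliations with one-sided branching}, Geom. Dedicata 96 (2003), 1--53.

\bibitem[Cal07]{CalBook} D. Calegari, \emph{Foliations and the geometry of 3-manifolds}, Oxford University Press, 2007.

\bibitem[D\v S14]{DS} W. Dicks and Z. \v Suni\'c, \emph{Orders on trees and free products of left-ordered groups}, arXiv:1405.1676.

\bibitem[HR57]{HR} A. Haefliger and G. Reeb, \emph{Vari\'et\'es (non s\'epar\'ees) \`a une dimension et structures feuillet\'ees du plan}, Enseign. Math. (2) 3 (1957), 107--125.

\bibitem[KR16]{KR} W. H. Kazez and R. Roberts, \emph{$C^{1,0}$ foliation theory}, arXiv:1605.03020.

\bibitem[Sco73]{Scott} G. P. Scott, \emph{Compact submanifolds of 3-manifolds}, J. London Math. Soc. (2) 7 (1973), 246--250.

\bibitem[Zha22]{ZhaoCat} B. Zhao, \emph{Left orderability and taut foliations with orderable cataclysm}, arXiv:2210.04719.

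\bibitem[Zha26a]{ZhaoOne} B. Zhao, \emph{Left orderability and taut foliations with one-sided branching}, Comment. Math. Helv. 101 (2026), 429--445.

\bibitem[Zha26b]{ZhaoFill} B. Zhao, \emph{Left-orderability in Dehn fillings of pseudo-Anosov mapping tori}, arXiv:2604.04629.

\bibitem[Zun24]{Zung} J. Zung, \emph{Taut foliations, left orders, and pseudo-Anosov mapping tori}, Geom. Topol. 28 (2024), 4191--4232; arXiv:2006.07706.

\end{thebibliography}

\end{document}
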